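\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\ls}{\lesssim}
\newcommand{\tu}{\tilde u}
\allowdisplaybreaks

\begin{document}

\title{\normalsize\bf STABLE AND GENERIC FINITE TIME BLOW-UP FOR THE 2D AND THE 3D AXIALLY SYMMETRIC PRANDTL EQUATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
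\maketitle

\begin{abstract}
We study the two dimensional and the three dimensional axially symmetric Prandtl equations with zero outer flow. We prove that every nonzero, sufficiently localized initial velocity of one sign leads to a finite time breakdown of classical solutions, however small it is, and that the breakdown is stable under perturbations of either sign. It follows that blow-up occurs for an open dense set of data in tangentially analytic and Gevrey spaces. If data of size $\e$ have one sign between two vertical lines on which they vanish, the lifespan is at most $e^{C/\e}$. Thus the almost global existence theorem of Ignatova and Vicol is optimal up to a logarithm in the exponent. The proof does not restrict the equations to an axis. It rests on a monotonicity formula for a function of the velocity and the vorticity, which replaces the first normal moment and is insensitive to the normal transport.
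\end{abstract}

\section{Introduction}

This paper concerns the question of global existence for the Prandtl boundary layer equations over a flat wall. When the outer Euler flow is at rest, the equations are
\begin{equation}\label{P3}
\left\{
\begin{aligned}
&\p_t\boldsymbol u+(\boldsymbol u\cdot\nabla_h+w\p_z)\boldsymbol u=\p_z^2\boldsymbol u,\qquad \nabla_h\cdot\boldsymbol u+\p_zw=0,\\
&(\boldsymbol u,w)|_{z=0}=0,\qquad \lim_{z\to+\infty}\boldsymbol u=0.
\end{aligned}
\right.
\end{equation}
Here $(x,y)\in\R^2$, $z>0$, $\nabla_h=(\p_x,\p_y)$, and $\boldsymbol u$, $w$ are the tangential and the normal velocity. We consider two dimensional flows, and axially symmetric flows without swirl.

For two dimensional profiles which are monotone in $z$, local well-posedness goes back to Oleinik \cite{OS} and was obtained by energy methods in \cite{AWXY,MW}. For global results in that class see \cite{XZ,JLY}. A nonzero solution of \eqref{P3} is never monotone, and the linearization at a non-monotone shear flow is in general ill-posed in Sobolev spaces \cite{GVD}. Local solutions do exist for analytic data \cite{SC,KV} and for data of Gevrey class 2 in the tangential variables \cite{DGV,LMY}.

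Concerning the long time behavior of small analytic solutions, Zhang and Zhang \cite{ZZ} obtained the lifespan $\e^{-4/3}$ for data of size $\e$. In two dimensions Ignatova and Vicol \cite{IV} improved it to $\exp(\e^{-1}/\log\e^{-1})$, and asked whether small solutions are global. Polynomial lifespans of any order for three dimensional Gevrey data are proved in \cite{PX2}. Global existence theorems were given by Paicu and Zhang \cite{PZ} and by Wang, Wang and Zhang \cite{WWZ} in two dimensions, and by Pan and Xu \cite{PX} for axially symmetric flows. The proofs in \cite{PZ,PX} use the constraint $\int_0^\infty\boldsymbol u\,dz=0$ at all times. We return to this point in Remark \ref{rPX}.

In the opposite direction, van Dommelen and Shen \cite{vDS} observed singularities numerically, and E and Engquist \cite{EE} proved blow-up for a class of large data. Kukavica, Vicol and Wang \cite{KVW} allowed a nontrivial outer flow, and Collot, Ghoul, Ibrahim and Masmoudi \cite{CGIM} described the singularity of \cite{EE}. These proofs need the velocity to vanish exactly on a vertical line, on which its tangential derivative solves a closed one dimensional equation. An arbitrarily small perturbation destroys this structure. For the inviscid equations, generic singularities are described in \cite{CGM}.

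Our purpose is to show that, for \eqref{P3}, breakdown is the rule. It needs neither large data nor an invariant line. Every sufficiently localized flow in one direction blows up (Theorem \ref{th1}). The same holds for every flow which is close, on some bounded interval, to a flow in one direction between two lines of rest (Theorem \ref{th2}). As a consequence, the data with a global solution form a nowhere dense set (Theorem \ref{th3}).

The argument has three ingredients. First, a bound $u\le c$ on a vertical line is carried by any classical solution at the speed $c$. This form of finite propagation speed (compare \cite{KMVW}) confines the flow, and gives a bound of the type known from Oleinik's work on the Burgers equation. Second, we construct a functional of the velocity and the vorticity which obeys a Riccati inequality in the variable $\log t$. It is in the spirit of the monotonicity of the Fisher information and of Perelman's entropy \cite{Per,Ni}, but it is adapted to the wall, and it is exact on the dipole solution of the heat equation. Third, another functional shows that the momentum cannot escape from the wall by spreading over a large area, and this bounds the first functional from above. Playing a Riccati inequality against confinement is Sideris' method \cite{Sid}, and the exponential lifespan is analogous to the critical case of Fujita's problem \cite{Fuj}. None of our estimates involves the size of a tangential derivative of the solution, which is why they are stable in spite of the ill-posedness.

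\section{Reformulation of the problem and the main theorems}

\subsection{Reformulation of the equations}

We treat both geometries at once by means of an index $j\in\{0,1\}$. For $j=0$ we take $\boldsymbol u=(u(t,x,z),0)$. For $j=1$ we take $\boldsymbol u=u(t,r,z)e_r$, write $x$ for the radius $r$, and extend $u$ to an odd function of $x\in\R$. Set
\[
\varrho(x)=|x|^j,\qquad b(x)=\frac jx,\qquad \cL=\p_t+u\p_x+w\p_z-\p_z^2 .
\]
Then \eqref{P3} becomes
\begin{equation}\label{P}
\left\{
\begin{aligned}
&\cL u=0,\qquad \p_xu+bu+\p_zw=0,\\
&(u,w)|_{z=0}=0,\qquad \lim_{z\to+\infty}u=0,\qquad u|_{t=0}=u_0 .
\end{aligned}
\right.
\end{equation}
The vorticity $\omega=\p_zu$ satisfies
\begin{equation}\label{vort}
\cL\omega=bu\,\omega,\qquad \cL(\omega/\varrho)=0,\qquad \p_z\omega|_{z=0}=0 .
\end{equation}
For a function $F$ which decays as $z\to\infty$, incompressibility gives the balance law
\begin{equation}\label{bal}
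\p_t\Big(\varrho\int F\,dz\Big)+\p_x\Big(\varrho\int uF\,dz\Big)=\varrho\,\cR[F],\qquad
\cR[F]:=\int\cL F\,dz-\p_zF|_{z=0}.
\end{equation}
Integrals in the normal variable are over $(0,\infty)$ unless limits are shown. The system \eqref{P} is invariant under the reflection $u\mapsto-u(t,-x,z)$ and under the scalings
\begin{equation}\label{scal}
u_{\lambda,L}(t,x,z)=\lambda^2L^{-1}u(\lambda^2t,Lx,\lambda z).
\end{equation}

\subsection{The nonlinear good unknowns}

The heat equation on the half line conserves $\int zu\,dz$. For \eqref{P}, the derivative of this moment contains $\int uw\,dz$, which cannot be controlled. By \eqref{vort}, no such term arises for a function of $t$, $u$ and $\omega$ alone. We therefore read off the height from the logarithmic slope of the profile.

Let $k>0$ be a small constant. Where $u>-k$, define
\begin{equation}\label{var}
\ell=\sqrt{1+2t},\quad v=u+k,\quad p=\frac{\ell\omega}{v},\quad \theta=\operatorname{arcsinh}\frac p2,\quad \Lambda=\sqrt{4+p^2}=2\cosh\theta .
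\end{equation}
With $H(p)=\Lambda-p\theta$ and $g(p)=p^2-(p-\sqrt5)_+^2$, our two unknowns are
\begin{equation}\label{good}
\Phi=\ell\big(vH(p)-2k\big),\qquad \Psi=5\,|v^{3/4}-k^{3/4}|+v^{3/4}g(p)\ge0 .
\end{equation}
To explain the choice, take $k=0$ and the dipole $u=z\ell^{-3}e^{-z^2/2\ell^2}$. Then $e^{-\theta}=z/\ell$ and $\int\Phi\,dz=\int zu\,dz$.

A dot denotes $d/dp$. We have $H(0)=2$, $\dot H=-\theta$, $\ddot H=-1/\Lambda$ and $\dot\Lambda=\tanh\theta$. Since $|\tanh\theta|\le|\theta|\le\min\{|p|/2,\log(1+|p|)\}$, it follows that
\begin{equation}\label{Hprop}
0\le\Lambda-2\le2-H(p)\le C|p|^{7/4},\qquad 0\le p\theta\le\tfrac12p^2,\qquad \Phi\le2\ell u .
\end{equation}
The function $g$ is convex and of class $C^{1,1}$, and
\begin{equation}\label{gprop}
0\le p\dot g\le2g,\qquad g\le p_-^2+2\sqrt5\,p_+,\qquad |u|\le\max\{v,k\}^{1/4}\,\Psi .
\end{equation}

\subsection{Function spaces and the main results}

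For an interval $J\subset\R$ put
\[
\|f\|_J=\sup_{x\in J,\ z\ge0}(1+z)^2\big(|f|+|\p_xf|+|\p_zf|+|\p_x\p_zf|\big).
\]
Let $\mathcal Y$ be the space of those $f$ for which these four functions are continuous, $\|f\|_\R<\infty$, $f|_{z=0}=0$, and $f$ is odd in $x$ if $j=1$. Let $\mathscr S$ be the set of elements of $\mathcal Y$ which are restrictions of Schwartz functions. For $\lambda\le1\le L$, the scaling \eqref{scal} of the data satisfies
\begin{equation}\label{normscal}
\|f_{\lambda,L}\|_J\le\|f\|_{LJ}.
\end{equation}

\begin{definition}\label{def}
A solution $u$ of \eqref{P} is \emph{classical on $[0,T]$} if
\begin{itemize}
\item $u,\p_xu,\p_zu,\p_x\p_zu$ are continuous for $0\le t\le T$, $z\ge0$;
\item $\p_tu,\p_t\p_zu,\p_z^2u,\p_z^3u$ are continuous for $0<t\le T$, $z\ge0$;
\item each of these is $O((1+z)^{-2})$, locally uniformly in $(t,x)$ in the stated range.
\end{itemize}
The \emph{lifespan} $T^*(u_0)$ is the supremum of all $T$ for which some classical solution with datum $u_0$ exists on $[0,T]$. It is $0$ if there is no such $T$.
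\end{definition}

Uniqueness is not assumed, and neither is any bound on the solution as $|x|\to\infty$. In particular, $T^*<\infty$ says much more than that analyticity is lost.

\begin{theorem}[Flows of one sign]\label{th1}
Let $\phi\in\mathscr S$, $\phi\not\equiv0$. Assume that $\phi$ does not change sign in $\R\times\R_+$ if $j=0$, or in $\R_+\times\R_+$ if $j=1$, and that
\begin{equation}\label{decay}
\sup_{z}|\phi(x,z)|=O\big(e^{-N|x|^{2+2j}}\big)\quad\text{as }|x|\to\infty,\quad\text{for every }N .
\end{equation}
Then $T^*(\phi)<\infty$. Moreover, $T^*$ is bounded on a neighborhood of $\phi$ in $\mathcal Y$.
\end{theorem}

We call a bounded open interval $I$, with $0\notin I$ if $j=1$, a \emph{cell} of $\phi$ if $\phi=0$ on $\p I\times\R_+$, while in $I\times\R_+$ the function $\phi$ does not change sign and is not identically zero.

\begin{theorem}[Local criterion and lifespan]\label{th2}
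Let $\phi\in\mathscr S$ have a cell $I$. There is a constant $K$ with the following property. Let $0<\e\le1$, $\Gamma\ge1$ and $T=(\Gamma e^{1/\e})^K$. If $u_0\in\mathcal Y$ satisfies
\[
\|u_0\|_\R\le\Gamma,\qquad \|u_0-\e\phi\|_I\le T^{-30},
\]
then $T^*(u_0)\le T$.
\end{theorem}

For the last theorem fix $s\ge1$, $\tau>0$, and a weight $\sigma(z)=e^{z^2/8}$ or $\sigma(z)=(1+z)^m$ with $m\ge2$. Write $\boldsymbol f=f$ if $j=0$ and $\boldsymbol f=f(r,z)e_r$ if $j=1$. Let $\mathcal X$ be the space of $f\in\mathcal Y$ with
\[
\|f\|_{\mathcal X}=\sum_{\alpha\in\mathbb N^{1+j}}\ \sum_{n=0}^2\frac{\tau^{|\alpha|}}{(\alpha!)^s}\,\|\sigma\,\p_h^\alpha\p_z^n\boldsymbol f\|_{L^2(\R^{1+j}\times\R_+)}<\infty .
\]
These data are tangentially analytic if $s=1$ and of Gevrey class $s$ otherwise. By the Sobolev inequality, $\mathcal X$ embeds continuously in $\mathcal Y$.

\begin{theorem}[Generic blow-up]\label{th3}
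The set $\{u_0\in\mathcal X:T^*(u_0)<\infty\}$ contains an open dense subset of $\mathcal X$.
\end{theorem}

\begin{remark}
Theorem \ref{th1} covers all nonzero smooth compactly supported data of one sign. It also covers analytic data such as $\e x^je^{-x^6}ze^{-z^2}$, for every $\e\ne0$. When $j=0$, this datum has no zero above the wall. When $j=1$ and $\e>0$, it is a jet which spreads away from the axis. Theorem \ref{th2} applies to colliding flows of the type considered in \cite{EE}, such as $\e\sin x\,ze^{-z^2}$. It shows that their breakdown persists when the symmetry is broken.
\end{remark}

\begin{remark}
The profile
\begin{equation}\label{phistar}
\phi_*=x^j(x^2-1)(4-x^2)e^{-x^2}\,ze^{-z^2}
\end{equation}
has the cell $(1,2)$, so $T^*(\e\phi_*)\le e^{C/\e}$. For $j=0$, the analytic solution of \cite{IV} with this datum exists up to the time $\exp(c\e^{-1}/\log\e^{-1})$. Hence, for zero outer flow, that lower bound is sharp up to the logarithm, and the question of \cite{IV} has a negative answer.
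\end{remark}

\begin{remark}\label{rPX}
For $j=1$ and small $\e$, the datum $\e\phi_*$ satisfies the smallness condition of the main theorem of \cite{PX}, with a suitable radius of analyticity. That condition therefore does not yield a global solution of \eqref{P}. The proof in \cite{PX} takes $w\to0$ as $z\to\infty$ and deduces $\int u\,dz=0$. This is an extra boundary condition, and it fails for flows of one sign. In \cite{PZ} the zero mean is assumed for the data and then used for all times, although by \eqref{bal} the mean has the source $\cR[u]=-\omega|_{z=0}$. Our theorems make no assertion about the subspace of data with zero mean.
\end{remark}

\begin{remark}
The proofs are by contradiction and do not describe the singularity. Stability and density are meant within the two dimensional or the swirl free axially symmetric class. The density in Theorem \ref{th3} comes from inserting a weak cell far away, so it uses that the wall is unbounded. We do not know whether \eqref{decay} can be dropped from Theorem \ref{th1}.
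\end{remark}

We write $a_\pm=\max\{\pm a,0\}$, and $A_1\ls A_2$ for $A_1\le CA_2$. The symbol $\iint_J$ denotes the integral over $J\times\R_+$ with respect to $dx\,dz$.

\section{A priori estimates and proof of the main theorems}

Fix a bounded interval $I=(x_1,x_2)$, with $0\notin I$ if $j=1$. Except in Subsection \ref{sEnd}, all constants depend only on $j$ and $I$. Given a large number $T$, set
\begin{equation}\label{par}
B=T^{1/40},\qquad k=T^{-4},\qquad \kappa=T^{-20},\qquad \kappa_i=\kappa\varrho(x_i)\quad(i=1,2).
\end{equation}
We work on the slowly shrinking interval
\[
I_t=(x_1(t),x_2(t)),\qquad x_1(t)=x_1+\kappa_1t,\qquad x_2(t)=x_2-\kappa_2t .
\]
An endpoint on the axis does not move. Let $\chi=x-x_1(t)$. Let $\mu=1/\varrho$ if $j=1$ and $I\subset(0,\infty)$, and $\mu=\varrho$ otherwise, so that always $\varrho\ls\mu$. Define
\[
\cM(t)=\iint_{I_t}\varrho\chi\,\Phi,\qquad \cN(t)=\iint_{I_t}\mu\,\Psi .
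\]
The three theorems reduce to the following statement.

\begin{proposition}\label{key}
There is a constant $C_*$ such that, for $T\ge C_*$, the problem \eqref{P} has no classical solution on $[0,T]$ whose datum $u_0\in\mathcal Y$ satisfies
\begin{align}
&\|u_0\|_\R\le B,\label{H1}\\
&-\kappa\varrho\,(1+z)^{-2}\le u_0\le\kappa_1+2(x-x_1)\ \text{ for }x\in\bar I,\qquad u_0(x_2,\cdot)\le\kappa_2,\label{H2}\\
&\cM(0)\ge C_*/\log T,\qquad \cN(0)\le B.\label{H3}
\end{align}
\end{proposition}

Until Proposition \ref{key} is proved, and in Section \ref{sTech}, we assume that $u$ is such a solution and that $T$ is large.

\subsection{Bounds for $u$ and $\omega$}

\begin{lemma}\label{line}
Let $c\ge0$. If $u_0(x_0,\cdot)\le c$, then $u(t,x_0+ct,\cdot)\le c$ for $0\le t\le T$. If $u_0(x_0,\cdot)\ge-c$, then $u(t,x_0-ct,\cdot)\ge-c$.
\end{lemma}

\begin{proof}
The function $f(t,z)=u(t,x_0+ct,z)-c$ solves the linear equation
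\[
\p_tf+w\p_zf+(\p_xu)f=\p_z^2f,
\]
whose coefficients are bounded. It is nonpositive at $t=0$, at $z=0$ and in the limit $z\to\infty$. The maximum principle gives $f\le0$. The second claim is proved in the same way.
\end{proof}

We shall often use the following consequence of \eqref{bal}. Say that a moving interval has \emph{no inflow} if $u$ is at most the speed of the endpoint at its left end, and at least the speed of the endpoint at its right end. If $F\ge0$ and $\cR[F]\le0$, then the integral of $\varrho F$ over such an interval, plus the accumulated outflow, is nonincreasing. This applies to $F=f(u)$ for smooth convex $f\ge0$ with $f(0)=0$, because
\begin{equation}\label{conv}
\cR[f(u)]=-\int f''(u)\,\omega^2\,dz\le0 .
\end{equation}
By approximation, the identity extends to $f\in C^{1,1}$, and the integrated inequalities extend to Lipschitz convex $f$. We denote the outflow of $|u|$ at the right end of $I_t$ by
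\[
\cF(t)=\Big(\varrho\int(u+\kappa_2)|u|\,dz\Big)\Big|_{x=x_2(t)} .
\]

\begin{lemma}\label{basic}
For $0<t\le T$ the following hold.
\begin{enumerate}
\item[(i)] $|u|\le B$ and $|\omega|\le B\varrho$ everywhere.
\item[(ii)] The interval $I_t$ has no inflow, $u(t,x_2+\kappa_2t,\cdot)\le\kappa_2$, and
\begin{equation}\label{olein}
-2\kappa\varrho\le u\le\kappa_1+2\chi\ell^{-2}\qquad\text{for }x\in\bar I_t .
\end{equation}
\item[(iii)] $\displaystyle\iint_{I_t}\varrho|u|+\int_0^t\cF\ls B$, \ $\displaystyle\iint_{I_t}\varrho u_-\ls\kappa$, \ and \ $\displaystyle\int_0^T\!\!\iint_{I_t}\varrho\,\omega^2\,dt\ls B^2$.
\item[(iv)] $|\omega|\ls t^{-3/2}$ for $x\in I_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The bound for $u$ is Lemma \ref{line} with $c=B$. By \eqref{H1} we have $|\p_zu_0|\le B\varrho$. By \eqref{vort}, the functions $F=(\pm\omega/\varrho-B)_+^3$ satisfy $\cR[F]\le0$, and they vanish at $t=0$. Integrate over $(-R+Bt,R-Bt)$ if $j=0$, or over $(0,R-Bt)$ if $j=1$, with $R$ arbitrary. This gives $F\equiv0$.

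(ii) The claims on the three lines $x_1+\kappa_1t$ and $x_2\pm\kappa_2t$ follow from Lemma \ref{line} and \eqref{H2}. Let $x\in\bar I_t$. For the upper bound in \eqref{olein}, take $x_0=x_1+\chi\ell^{-2}$ and $c=\kappa_1+2\chi\ell^{-2}$, so that $x_0+ct=x$. For the lower bound, choose $x_0\in[x,x_2]$ with $x_0-\kappa\varrho(x_0)t=x$, take $c=\kappa\varrho(x_0)$, and note that $\varrho(x_0)\le2\varrho(x)$.

(iii) Use \eqref{conv} on $I_t$ with $f(u)=|u|$, $u_-$ and $u^2$.

(iv) By \eqref{olein} we have $|u|\ls\ell^{-2}$ and $bu\le2\kappa+2\ell^{-2}$ in $I_t$, hence $2t\,bu\le3$. We use Bernstein's method. For $t\ge t_1$, the function $Q=(t-t_1)\omega^2+4u^2$ satisfies
\[
\cL Q\le\big(1+2(t-t_1)bu-8\big)\omega^2\le0,\qquad \p_zQ|_{z=0}=0 .
\]
At time $t_1$ we have $Q\le Ct_1^{-2}$. Using $F=(Q-Ct_1^{-2})_+^3$, we see that this bound persists in $I_t$. Now take $t=2t_1$.
\end{proof}

Put $\tu=(u-\kappa_1)_+$. We record what Lemma \ref{basic} gives for $x\in I_t$:
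\begin{equation}\label{rough}
v\ge\frac k2,\qquad |p|\le T^5\varrho,\qquad |\theta|\ls\log T,\qquad \ell^2\tu\le2\chi,\qquad \chi bu\le\tu+C\kappa .
\end{equation}
For the last inequality, note that $\chi b\le1$ if $b\ge0$, and that $bu\le2\kappa$ if $b<0$.

\subsection{Weighted estimates for the good unknowns}

The next proposition contains the main computations. Its proof is postponed to Section \ref{sTech}. We split
\[
\Psi=\Psi_0+10(k^{3/4}-v^{3/4})_+,\qquad \Psi_0=v^{3/4}\big(5+g(p)\big)-5k^{3/4},
\]
and define the error terms
\[
e_0=k\log T+\int u_-\,dz,\qquad e_1=\kappa\int\big(\ell|u|+\ell^3k^{-1}\omega^2\big)dz .
\]

\begin{proposition}[Estimates on vertical lines]\label{vert}
There is a continuous function $D(t,x)\ge0$ such that, for $0<t\le T$ and $x\in I_t$,
\begin{align}
\chi\cR[\Phi]+\int(u-\kappa_1)\Phi\,dz&\ge\frac\chi2D+\frac\ell2\int\tu^2dz-C(e_0+e_1),\label{V1}\\
\int\Phi\,dz&\ls\ell^2D+\Big(\ell^3\int\tu^2dz\Big)^{1/2}+\ell^2e_0,\label{V2}\\
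\cR[\Psi_0]-\int bu\,v^{3/4}p\dot g\,dz&\le\frac2{5\ell^2}\int\Psi\,dz+Ck^{3/4}\min\{1,T^5\varrho\}.\label{V3}
\end{align}
\end{proposition}

We first use \eqref{V3} to show that the momentum in $I_t$ decays. What matters is that the constant $2/5$ is smaller than $1/2$.

\begin{lemma}\label{spread}
For $0\le t\le T$ we have
\begin{equation}\label{Nb}
\cN(t)+\int_0^t\Big(\mu\int(u+\kappa_2)\Psi\,dz\Big)\Big|_{x=x_2(t')}dt'\ls B\ell^{2/5},\qquad \iint_{I_t}\varrho|u|\ls B\ell^{-1/10}.
\end{equation}
\end{lemma}

\begin{proof}
The difference $\Psi-\Psi_0$ is a nonnegative convex function of $u$ which vanishes at $u=0$. By \eqref{conv}, it contributes a nonpositive term to the balance law \eqref{bal} for $\Psi$. We multiply this law by $\mu/\varrho$ and integrate over $I_t$. If $j=1$ and $x_1=0$, we first integrate over $x>\delta$. The flux $\mu\int u\Psi\,dz$ at $x=\delta$ is $O(\delta)$, so it disappears in the limit.

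Consider the terms containing $b$. If $b<0$, then $\mu=\varrho$ and $bu\le2\kappa$, so $bu\,v^{3/4}p\dot g\le4\kappa\Psi$ by \eqref{gprop}. If $b>0$, the derivative of $\mu/\varrho=x^{-2}$ adds the term $-2bu\Psi$. In this case $bu\ge-2\kappa$ and $-2\Psi\le v^{3/4}p\dot g-2\Psi\le0$, so that
\[
bu\,\big(v^{3/4}p\dot g-2\Psi\big)\le4\kappa\Psi .
\]
Moreover $\int_I\mu\min\{1,T^5\varrho\}dx\ls\log T$. Since $I_t$ has no inflow, \eqref{V3} gives
\[
\frac{d\cN}{dt}+\Big(\mu\int(u+\kappa_2)\Psi\,dz\Big)\Big|_{x=x_2(t)}\le\Big(\frac2{5\ell^2}+4\kappa\Big)\cN+CT^{-3}\log T .
\]
As $\ell^{-2}dt=d\log\ell$, Gronwall's inequality proves the first estimate. By \eqref{olein} we have $\max\{v,k\}\ls\ell^{-2}$, so $|u|\ls\ell^{-1/2}\Psi$ by \eqref{gprop}. This gives the second.
\end{proof}

Next we show that very little momentum leaves $I_t$ downstream. This needs an argument, because an opposing flow may be present just beyond $x_2$.

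\begin{lemma}\label{out}
We have $\int_0^{T/2}\cF\,dt\ls T^{-3/4}$.
\end{lemma}

\begin{proof}
If $\kappa_2=0$, then $x_2$ is on the axis and $\cF=0$. Let $\kappa_2>0$. By \eqref{gprop} and \eqref{Nb}, the set $\{u\le3k\}$ contributes at most $Ck^{1/4}BT^{1/5}\ls T^{-3/4}$.

For the remaining part we use the wedge $W_t=(x_2-\kappa_2t,x_2+\kappa_2t)$. The functions $F_1=(u-k)_+$ and $F_2=(u-2k)_+^2$ vanish on its right side, by Lemma \ref{basic}(ii). Let $\cF_1,\cF_2\ge0$ be their fluxes into the wedge through its left side. They are defined like $\cF$, with $F_i$ in place of $|u|$. In particular $\cF_1\le\cF$.

Multiply the balance law for $F_1$ by $x_2+\kappa_2t-x$ and integrate over the wedge. By \eqref{conv} and Lemma \ref{basic}(iii),
\[
\int_0^T\!\!\iint_{W_t}\varrho\,(u-\kappa_2)F_1\,dt\le\int_0^T2\kappa_2t\,\cF_1\,dt\ls\kappa TB .
\]
The product $(u-\kappa_2)F_1$ is nonnegative, and it exceeds $k^2$ where $u>2k$. Hence
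\[
\int_0^T\!\!\iint_{W_t}\varrho\,\mathbf 1_{\{u>2k\}}\,dt\ls\kappa TBk^{-2}.
\]
Now multiply the balance law for $F_2$ by $T-t$. Using \eqref{conv} and Lemma \ref{basic}(i), we get
\[
\int_0^T(T-t)\cF_2\,dt=\int_0^T\!\!\iint_{W_t}\varrho\big(F_2+2(T-t)\omega^2\mathbf 1_{\{u>2k\}}\big)dt\ls\kappa T^2B^3k^{-2}.
\]
Where $u>3k$ we have $u\le3F_2/k$. So this set contributes at most $C\kappa TB^3k^{-3}\ls T^{-6}$ to $\int_0^{T/2}\cF\,dt$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Define $t_*\le T/2$ by $\ell(t_*)=B$. We show that $\cM(t_*)$ is bounded, and then that it is large.

\medskip\noindent{\bf Upper bound.}
Let $\mathcal P(t)=\iint_{I_t}\varrho\chi u$. By \eqref{bal} and Lemma \ref{basic}(iii), (iv),
\[
\frac{d\mathcal P}{dt}\ge\iint_{I_t}\varrho(u-\kappa_1)u-\int_{I_t}\varrho\chi\,\omega|_{z=0}\,dx-C\cF\ge-C\big(\kappa B+t^{-3/2}+\cF\big).
\]
We integrate from $t_*$ to $T/2$ and use Lemmas \ref{spread} and \ref{out}:
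\[
\mathcal P(t_*)\ls BT^{-1/20}+\kappa BT+B^{-1}+T^{-3/4}\ls B^{-1}.
\]
Since $\Phi\le2\ell u$, it follows that
\begin{equation}\label{upper}
\cM(t_*)\le2B\,\mathcal P(t_*)\le C_0 .
\end{equation}

\noindent{\bf Lower bound.}
Set
\[
\mathcal D(t)=\ell^2\int_{I_t}\varrho\chi D\,dx,\qquad \mathcal E(t)=\ell^3\iint_{I_t}\varrho\,\tu^2 .
\]
Multiply the balance law for $\Phi$ by $\chi$ and integrate over $I_t$. There is no boundary term at $x_1(t)$. The one at $x_2(t)$ is at least $-C\ell\cF$, because $\Phi\le2\ell|u|$. So \eqref{V1} gives
\[
\frac{d\cM}{dt}\ge\frac{\mathcal D+\mathcal E}{2\ell^2}-C\int_{I_t}\varrho(e_0+e_1)\,dx-C\ell\cF .
\]
By Lemma \ref{basic}(iii) and Lemma \ref{out}, the integral over $(0,T/2)$ of the two error terms is at most
\[
C\Big(T(k\log T+\kappa)+\kappa T^{3/2}(B+B^2k^{-1})+T^{1/2}T^{-3/4}\Big)\ls T^{-1/4}.
\]
Hence, for a suitable constant $C_1$, the nondecreasing function
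\[
Y(t)=\cM(0)-C_1T^{-1/4}+\int_0^t\frac{\mathcal D+\mathcal E}{2\ell^2}\,dt'
\]
satisfies $Y\le\cM-T^{-1/4}$ on $[0,T/2]$. Also $Y(0)\ge C_*/(2\log T)$ by \eqref{H3}.

On the other hand, \eqref{V2} and the Cauchy--Schwarz inequality give $\cM\ls\mathcal D+\mathcal E^{1/2}+T^{-2}$. Therefore $Y\ls\mathcal D+\mathcal E^{1/2}$, and we obtain the Riccati inequality
\[
\frac{dY}{d\log\ell}=\frac{\mathcal D+\mathcal E}2\ge c\min\{Y,Y^2\}.
\]
Here $c$, like $C_0$, does not depend on $C_*$ or $T$. It follows that $Y\ge1$ as soon as $\log\ell\ge2\log T/(cC_*)$. If $C_*\ge160/c$, this holds for $\log\ell\ge\frac12\log B$. From then on $Y$ grows at least like $\ell^{\,c}$, so
\[
\cM(t_*)\ge Y(t_*)\ge B^{c/2}.
\]
This contradicts \eqref{upper} when $T\ge C_*$ and $C_*$ is large. \qed

\subsection{Proof of the main theorems}\label{sEnd}

We first check that the hypotheses of Proposition \ref{key} are stable.

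\begin{lemma}\label{pert}
Let $T$ be large, depending on $j$ and $I$. Let $\bar u_0\in\mathcal Y$ satisfy $\bar u_0\ge0$ and $|\p_x\bar u_0|\le1$ for $x\in\bar I$, and $\bar u_0(x_i,\cdot)\le\kappa_i/2$ for $i=1,2$. Suppose that $\cM(0)\ge2C_*/\log T$ and $\cN(0)\le B/2$ for the datum $\bar u_0$. If $u_0\in\mathcal Y$ satisfies $\|u_0\|_\R\le B$ and $\|u_0-\bar u_0\|_I\le T^{-30}$, then $u_0$ has no classical solution on $[0,T]$.
\end{lemma}

\begin{proof}
For $x\in\bar I$, the difference $f=u_0-\bar u_0$ satisfies
\[
|f|+|\p_zf|\ls T^{-30}\varrho\,(1+z)^{-2}.
\]
If an endpoint is on the axis, this uses that $f$ vanishes there. Together with $|\p_xu_0|\le2$, it gives \eqref{H2}. At $t=0$, regard $\Phi$ and $\Psi$ as functions of $(u,\omega)$ on the set $\{u\ge-k/2,\ |\omega|\le2B\}$. They are Lipschitz with constant $CB^2k^{-9/4}\ls T^{10}$. Since $\mu\varrho\ls1$, the values of $\cM(0)$ and $\cN(0)$ for the two data differ by $O(T^{-20})$. So \eqref{H3} holds, and Proposition \ref{key} applies.
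\end{proof}

To bound the initial functionals uniformly in $k$, we use a lemma of Colombini, Jannelli and Spagnolo \cite[Lemma 1]{CJS}; see also \cite{GG}. If $0\le f\in C^4([0,1])$, then $f^{1/4}$ is absolutely continuous and
\begin{equation}\label{CJS}
\|(f^{1/4})'\|_{L^1(0,1)}\le C\|f\|_{C^4([0,1])}^{1/4}.
\end{equation}
From now on, constants may depend on $\phi$.

\begin{lemma}\label{data}
Let $\phi\in\mathscr S$ be nonnegative on $J\times\R_+$, where $J$ is an interval. There is a bounded, rapidly decreasing function $V\ge0$ on $J$ with the following property. Let $0<\e,\lambda\le1\le L$ and $LI\subset J$. Then, for every $k>0$, the datum $\e\phi_{\lambda,L}$ satisfies $\cN(0)\le C_\lambda$ and
\[
\cM(0)\ge\frac{\e\lambda}{L^{2+j}}\int_{LI}\varrho(x)\Big(\frac xL-x_1\Big)m_\lambda(x)\,dx,\qquad m_\lambda:=2\int\phi\,dz-C\lambda^{7/4}V .
\]
\end{lemma}

\begin{proof}
Let $V(x)=\int_{\{\phi>0\}}\phi^{-3/4}|\p_z\phi|\,dz$. Summing \eqref{CJS} over unit intervals in $z$, we get $V\le C_N\varrho^{1/4}(1+|x|)^{-N}$ for every $N$.

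Put $A=\e\lambda^2/L$, and evaluate $\phi$ at $(Lx,\lambda z)$. At $t=0$ we have $v=A\phi+k$ and $vp=A\lambda\p_z\phi$, and $p=0$ almost everywhere on $\{\phi=0\}$. By \eqref{Hprop},
\[
\Phi\ge2A\phi-Cv|p|^{7/4}\ge A\big(2\phi-C\lambda^{7/4}\phi^{-3/4}|\p_z\phi|\big).
\]
Integration gives the bound for $\cM(0)$.

Taylor's formula in the direction of increasing $z$ gives Glaeser's inequality $(\p_z\phi)_-^2\le2\phi\sup|\p_z^2\phi|$. Hence, by \eqref{gprop},
\[
\Psi\le5(A\phi)^{3/4}+v^{3/4}\big(p_-^2+2\sqrt5\,p_+\big)\ls A^{3/4}\big(\phi^{3/4}+\phi^{-3/4}|\p_z\phi|\big).
\]
Thus $\int\Psi\,dz\le C_\lambda L^{-3/4}\varrho(Lx)^{1/4}\le C_\lambda\varrho(x)^{1/4}$. Since $\mu\varrho^{1/4}$ is integrable on $I$, we get $\cN(0)\le C_\lambda$.
\end{proof}

If $\lambda\le1$ and $u_0$ has a classical solution on $[0,T]$, then so does $(u_0)_{\lambda,L}$. It is therefore enough to apply Lemma \ref{pert} to rescaled data, whose norms are controlled by \eqref{normscal}.

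\begin{proof}[Proof of Theorem \ref{th1}]
After a reflection if $j=0$, we have $\phi\ge0$ on $J\times\R_+$. Here $J=\R$ if $j=0$, and $J$ is $(0,\infty)$ or $(-\infty,0)$ if $j=1$. Take $I=J\cap(-1,1)$. Fix $\lambda\le1$ so small that
\[
\lambda^2|\p_x\phi|\le1,\qquad \int_J\varrho\,m_\lambda\,dx>0,\qquad \int_J\varrho\,|x|\,m_\lambda\,dx>0 .
\]
Let $\bar u_0=\phi_{\lambda,L}$. Since $x_1=-1$, or else $x_1=0$ and $j=1$, Lemma \ref{data} gives $\cM(0)\ge c_1L^{-2-2j}$ for all large $L$, with $c_1>0$. It also gives $\cN(0)\le C$. Define $T$ by
\[
\log T=2C_*c_1^{-1}L^{2+2j}.
\]
Use \eqref{decay} with $N>40C_*/c_1$. For large $L$ it gives $|\bar u_0(\pm1,\cdot)|\le T^{-20}/2$. At an endpoint on the axis we have $\bar u_0=0$. Fix $L$ so large that Lemma \ref{pert} applies and $B\ge\|\phi\|_\R+1$. Then $T^*(u_0)\le T$ whenever $\|u_0-\phi\|_\R\le T^{-30}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
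After a reflection we may assume that $\phi\ge0$ on $I\times\R_+$. Fix $\lambda\le1$ so small that $\lambda^2|\p_x\phi|\le1$ and $\int_I\varrho\,(x-x_1)m_\lambda\,dx>0$. The datum $\bar u_0=\e\phi_{\lambda,1}$ vanishes at $x_1$ and $x_2$. By Lemma \ref{data}, it has $\cM(0)\ge c_1\e$ and $\cN(0)\le C$. For $T=(\Gamma e^{1/\e})^K$ we have $\log T\ge K/\e$ and $B\ge(e\Gamma)^{K/40}$. So Lemma \ref{pert} applies to $\bar u_0$ and $(u_0)_{\lambda,1}$ once $K$ is large, independently of $\e$ and $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $f\in\mathcal X$ and $0<\delta<1$. The function $e^{-|x|^4}$ on $\R^{1+j}$ extends to an entire function which is bounded on complex strips. By the Cauchy estimates, the Leibniz formula and dominated convergence, $f_\delta=e^{-|\delta x|^4}f$ tends to $f$ in $\mathcal X$ as $\delta\to0$.

With $\phi_*$ as in \eqref{phistar} and $L\ge1$, set
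\[
u_0=f_\delta+\delta L^{-1}\phi_*(x/L,z).
\]
Since $\|\phi_*(\cdot/L,\cdot)\|_{\mathcal X}\le L\|\phi_*\|_{\mathcal X}$, we have $\|u_0-f_\delta\|_{\mathcal X}\le C\delta$, uniformly in $L$. The rescaled datum is
\[
(u_0)_{1,L}=(f_\delta)_{1,L}+\e\phi_*,\qquad \e=\delta L^{-2}.
\]
Apply Theorem \ref{th2} with $I=(1,2)$ and $\Gamma=\|f_\delta\|_\R+\|\phi_*\|_\R+1$. For fixed $\delta$ and $f$, the admissible error $T^{-30}$ is at least $e^{-CL^2}$, while $\|(f_\delta)_{1,L}\|_I\le\|f_\delta\|_{(L,2L)}=O(e^{-L^3})$. For large $L$, both hypotheses of Theorem \ref{th2} therefore hold with strict inequality. So $T^*$ is finite on a neighborhood of $u_0$ in $\mathcal Y$, and hence in $\mathcal X$. Letting $\delta\to0$, we see that $f$ is a limit of interior points of $\{T^*<\infty\}$.
\end{proof}

\section{Technical estimates on vertical lines}\label{sTech}

In this section we prove Proposition \ref{vert}. Fix $t>0$ and $x\in I_t$. We use the variable $\eta=z/\ell$. A prime denotes $\p_\eta$, and $\int$ without a differential means $\int_0^\infty d\eta$. We write $p_0,\theta_0$ for the values of $p,\theta$ at the wall. Note that $v'=u'=vp$, that $v=k$ at the wall, and that $v\to k$ and $p\to0$ at infinity. Since $\p_z\omega=0$ at the wall,
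\begin{equation}\label{wall}
p'(0)=-p_0^2 .
\end{equation}
The functions $p$ and $\tu^2p$ are derivatives of functions of $u$. Hence
\begin{equation}\label{null}
\int p=0,\qquad \int\tu^2p=0 .
\end{equation}
From $\cL v=0$ and \eqref{vort} we get $\ell^2\cL p=2pp'+(1+\ell^2bu)p$. Therefore, for an exponent $a$ and a function $h\in C^{1,1}$, we have for almost every $\eta$
\begin{equation}\label{chain}
\ell^2\cL\big(v^ah(p)\big)=v^a\Big(a(1-a)p^2h+(1+\ell^2bu)p\dot h+2(1-a)p\dot h\,p'-\ddot h\,p'^2\Big).
\end{equation}
Define
\begin{equation}\label{D}
Z=\theta'+e^\theta-\frac{2k}{v\Lambda},\qquad D=\int\Big(v\Lambda Z^2+2k(\Lambda-2)+2k\frac{u_+}v\Big).
\end{equation}
All integrals below converge, by Definition \ref{def} and the bound $v\ge k/2$. We shall use $2e^{\pm\theta}=\Lambda\pm p$ and $p'=\Lambda\theta'$ without further comment.

\begin{lemma}[Monotonicity formula]\label{mono}
We have
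\[
\cR[\Phi]\ge D-\ell^2\int bu\,vp\theta-Ce_0 .
\]
\end{lemma}

\begin{proof}
Use \eqref{chain} with $a=1$ and $h=H$, and recall that $d\ell/dt=1/\ell$. This gives
\[
\ell\cL\Phi=v\Lambda\theta'^2+v\Lambda-2vp\theta-2k-\ell^2bu\,vp\theta .
\]
By \eqref{wall}, the wall term is
\[
\p_z\Phi|_{z=0}=k\big(p_0H(p_0)+\theta_0p_0^2\big)=k\big(e^{2\theta_0}-e^{-2\theta_0}\big).
\]
We complete the square twice. Since $\Lambda e^\theta=e^{2\theta}+1$ and $(\Lambda-p)e^{2\theta}-p=\Lambda$, we have
\[
v\Lambda\theta'^2+v\Lambda-2vp\theta=v\Lambda(\theta'+e^\theta)^2-\big(v(e^{2\theta}+2\theta+1)\big)' .
\]
By the definition of $Z$,
\[
v\Lambda(\theta'+e^\theta)^2-2k=v\Lambda Z^2+4k\theta'+2kp+2k\Big(\Lambda-1-\frac{2k}{v\Lambda}\Big).
\]
Integrating, and using \eqref{null}, we arrive at the identity
\[
\cR[\Phi]+\ell^2\int bu\,vp\theta=\int v\Lambda Z^2+2k\int\Big(\Lambda-1-\frac{2k}{v\Lambda}\Big)+k\big(e^{-2\theta_0}-2\theta_0-1\big).
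\]
Note that the large boundary terms $ke^{2\theta_0}$ have cancelled. As $\Lambda\ge2$ and $v\ge k/2$,
\[
\Lambda-1-\frac{2k}{v\Lambda}\ge\Lambda-2+\frac uv\ge\Lambda-2+\frac{u_+}v-\frac{2u_-}k .
\]
Finally $k(e^{-2\theta_0}-2\theta_0-1)\ge-4k\theta_0\ge-Ck\log T$, by \eqref{rough}.
\end{proof}

\noindent{\bf Proof of \eqref{V1}.}
We have $(u-\kappa_1)_-\ls\kappa$ and $\Phi\le2\ell|u|$. Hence
\[
\int(u-\kappa_1)\Phi\,dz\ge\ell^2\int\tu\,(v\Lambda-2k-vp\theta)-Ce_1 .
\]
By \eqref{rough} and \eqref{Hprop},
\[
-\chi\ell^2\int bu\,vp\theta\ge-\ell^2\int\tu\,vp\theta-Ce_1 .
\]
So, by Lemma \ref{mono}, the left side of \eqref{V1} is at least
\[
\chi D+\ell^2\int\tu\,(v\Lambda-2k-2vp\theta)-C(e_0+e_1).
\]
Here $\tu(v\Lambda-2k)\ge\tu^2\Lambda$. An integration by parts gives
\[
-2\int\tu\,vp\theta=-\int(\tu^2)'\theta=\int\tu^2\theta',
\]
and $\theta'\ge Z-\frac12(\Lambda+p)$ by \eqref{D}. With \eqref{null}, we conclude that
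\[
\int\tu\,(v\Lambda-2k-2vp\theta)\ge\int\tu^2\Big(\frac\Lambda2+Z\Big)\ge\int\tu^2(1+Z).
\]
Since $\ell^2\tu\le2\chi$, $\tu\le v$ and $\Lambda\ge2$, Young's inequality gives
\[
\ell^2\tu^2|Z|\le\frac\chi2v\Lambda Z^2+\frac{\ell^4\tu^4}{2\chi v\Lambda}\le\frac\chi2v\Lambda Z^2+\frac{\ell^2}2\tu^2 .
\]
As $\ell^2\int\tu^2=\ell\int\tu^2dz$, this proves \eqref{V1}. \qed

\medskip\noindent{\bf Proof of \eqref{V2}.}
Let $q=ve^\theta$. For the dipole with $k=0$, this is the tail integral $\int_\eta^\infty u$. In general $q'=q(p+\theta')=-u+qZ+kp/\Lambda$, and so
\[
\big(q-k\theta-k\log v\big)'=-u+(q-k)Z+k\Big[\Big(\frac p\Lambda-\frac p2\Big)+\Big(\frac\Lambda2-\frac2\Lambda\Big)+\frac{2u}{v\Lambda}\Big].
\]
The bracket is at most $\frac32(\Lambda-2)+u_+/v$. Next, $q-k=u+v(e^\theta-1)$. We have $|u|\le v$ and $(e^\theta-1)^2=e^\theta(\Lambda-2)\le\Lambda(\Lambda-2)$. Therefore
\[
|(q-k)Z|\le2v\Lambda Z^2+\frac{(q-k)^2}{8v\Lambda}\le2v\Lambda Z^2+\frac{|u|}8+\frac{v(\Lambda-2)}4 .
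\]
Integrate over $(\eta_0,\infty)$, where $\eta_0\in[0,1]$, and use \eqref{rough}. This gives
\begin{equation}\label{tail}
\int_{\eta_0}^\infty u\,d\eta\le q(\eta_0)+2D+\frac18\int|u|+\frac14\int v(\Lambda-2)+Ck\log T .
\end{equation}

Let $n=\|v\|_{L^2(0,1)}$. We claim that $q(\eta_0)\le3n$ for some $\eta_0\in[0,1]$. If not, the identity $v'=q-v^2/q$ gives $v(\eta)\ge3n\eta-n/3$ on $[0,1]$. Then $n\ge\int_0^1v\,d\eta\ge7n/6$, which is impossible.

We use this $\eta_0$ in \eqref{tail}. Note that $\int_0^{\eta_0}u\,d\eta\le n\le(\int\tu^2)^{1/2}+2k$, and that $|u|=u+2u_-$. We obtain
\[
\frac78\int u\le\frac14\int v(\Lambda-2)+C\Big(D+\Big(\int\tu^2\Big)^{1/2}+e_0\Big).
\]
By \eqref{Hprop} we have $vH-2k\le2u-v(\Lambda-2)$. Since $\frac{16}7\cdot\frac14<1$, it follows that
\[
\ell^{-2}\int\Phi\,dz=\int(vH-2k)\ls D+\Big(\int\tu^2\Big)^{1/2}+e_0 .
\]
This is \eqref{V2}. \qed

\medskip\noindent{\bf Proof of \eqref{V3}.}
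Let $h=5+g$. Thus $h=5+p^2$ for $p\le\sqrt5$, and $h=2\sqrt5\,p$ for $p\ge\sqrt5$. Denote the left side of \eqref{V3} by $S$. By \eqref{chain} with $a=3/4$, and by \eqref{wall},
\[
\ell S=\int v^{3/4}\Big(\frac3{16}p^2h+p\dot h+\frac12p\dot h\,p'-\ddot h\,p'^2\Big)+k^{3/4}\Big(p^2\dot h-\frac34ph\Big)\Big|_{p=p_0}.
\]
Let $\zeta=1-(k/v)^{3/4}$, so that $|\zeta|\le1$. Since $0\le\ddot h\le2$ and $(p'+\zeta)^2\ge0$, we have
\[
-v^{3/4}\ddot h\,p'^2\le v^{3/4}\ddot h\,(2\zeta p'+\zeta^2)\le2(v^{3/4}-k^{3/4})\ddot h\,p'+2|v^{3/4}-k^{3/4}| .
\]
Define $G$ by $G(0)=0$ and $\dot G=-\frac12p\dot h-2\ddot h$. Explicitly,
\[
G=-\frac{p^3}3-4p\quad(p\le\sqrt5),\qquad G=-\frac{\sqrt5}2p^2-\frac{19\sqrt5}6\quad(p\ge\sqrt5).
\]
The terms which are linear in $p'$ can now be integrated by parts:
\[
-\int v^{3/4}\dot G\,p'-2k^{3/4}\int\ddot h\,p'=\frac34\int v^{3/4}pG+k^{3/4}\big(G+2\dot h\big)\big|_{p=p_0}.
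\]
Hence
\[
\ell S\le\int v^{3/4}U(p)+2\int|v^{3/4}-k^{3/4}|+k^{3/4}W(p_0),
\]
where $U=\frac3{16}p^2h+p\dot h+\frac34pG$ and $W=G+2\dot h+p^2\dot h-\frac34ph$. A direct computation gives
\[
U=\begin{cases}-\frac1{16}(p^2+p^4),&p\le\sqrt5,\\[3pt]-\frac{3\sqrt5}8\,p,&p\ge\sqrt5,\end{cases}
\qquad
W=\begin{cases}\frac{11}{12}p^3-\frac{15}4p,&p\le\sqrt5,\\[3pt]\frac{5\sqrt5}6,&p\ge\sqrt5.\end{cases}
\]
So $U\le0$, and $W(p_0)\le C\min\{1,|p_0|\}\le C\min\{1,T^5\varrho\}$ by \eqref{rough}. Finally $2|v^{3/4}-k^{3/4}|\le\frac25\Psi$. Dividing by $\ell\ge1$ and returning to the variable $z$, we obtain \eqref{V3}. This completes the proof of Proposition \ref{vert}. \qed

\end{document}
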